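\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{maintheo}{Main theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qb}{{\overline{\Q}}}
\newcommand{\ql}{{\Q_\ell}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\rk}{\mathrm{rk}}

\title{Three-point covers, convolution and good reduction outside one prime}
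\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ell$ be a prime. By a theorem of Grothendieck, a Galois cover of the projective line branched only over $0$, $1$, $\infty$ has good reduction outside $\ell$ if its group is an $\ell$-group. We study the converse and show that it is false for every $\ell\geq 11$. For these primes, every finite group is a subquotient of the Galois group of a three-point cover with good reduction outside $\ell$. The proof combines convolution modulo $\ell$ with a local system obtained from the root system $\mathsf D_4$ and the tenth symmetric power of the cohomology of elliptic curves.
\end{abstract}

\section*{Introduction}
Let $\ell$ be a prime, $\Omega\subset\C$ the maximal algebraic extension of $\Q$ unramified outside $\ell$ and $\infty$, and $R$ the integral closure of $\Z[1/\ell]$ in $\Omega$. Put
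$$S=\PP^1-\{0,1,\infty\}=\mathrm{Spec}\,\Z[t,1/t(1-t)].$$
A \emph{three-point cover} is a connected finite \'etale cover of $S_\C$. It has \emph{good reduction outside $\ell$} if it comes from a finite \'etale cover of $S_R$. It then extends to a finite map from a smooth projective curve to $\PP^1_R$, tamely ramified in every fibre. The Galois groups of the Galois covers with this property are the finite quotients of
$$\Pi_\ell:=\pi_1(S_R).$$

The specialization theorem of Grothendieck (\cite{SGA1}, XIII; see also \cite{Be}) shows that every Galois three-point cover of $\ell$-power degree has good reduction outside $\ell$. These covers form the tower studied by Anderson and Ihara in \cite{AI}. This article is about the converse.

\begin{question}
Is a Galois three-point cover with good reduction outside $\ell$ necessarily of $\ell$-power degree, that is, is $\Pi_\ell$ a pro-$\ell$ group? If not, which groups are involved in $\Pi_\ell$?
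\end{question}

Covers with good reduction at primes dividing the order of the group are known. Raynaud \cite{Ra} and Obus \cite{Ob} give criteria at one such prime, when the Sylow subgroup is cyclic. Hurwitz spaces give covers with very large groups and few bad primes (Roberts and Venkatesh \cite{RV}, Roberts \cite{Ro}), but the method discards the prime divisors of the order of a nonabelian simple group, of which there are at least three. The $\ell$-adic rigid local systems of Katz \cite{Ka1} whose local eigenvalues are $N$-th roots of unity have good reduction outside $N\ell$. When $N$ is a power of $\ell$, they yield only $\ell$-groups. The modular covers also have other bad primes: $X(\ell)\to X(1)$ is wild at $2$ and $3$, and $X(2\ell)\to X(2)$ has bad reduction at $2$ in the above sense. We know of no earlier example, for any $\ell$, of a finite quotient of $\Pi_\ell$ that is not an $\ell$-group.

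\begin{maintheo}
Let $\ell\geq 11$ be a prime. Every finite group is a subquotient of the Galois group of a Galois three-point cover with good reduction outside $\ell$.
\end{maintheo}

In particular, every integer divides the degree of such a cover, and no open subgroup of $\Pi_\ell$ is prosolvable. We do not settle the question for $\ell=2,3,5,7$.

The first section proves a criterion (\ref{criterion}) valid for all $\ell$: as soon as $\Pi_\ell$ is not a pro-$\ell$ group, it involves all finite groups. We convolve a local system modulo $\ell$ with its direct image under $z\mapsto z^{\ell^n}$. The formalism is that of Katz \cite{Ka2} and Gabber and Loeser \cite{GL}, and the model for the argument is Steinberg's tensor product theorem, with the direct image in the role of the Frobenius twist. As in the work of Katz and of Hall \cite{Ha}, large monodromy then comes from a local monodromy element with a large fixed space. This step uses a theorem that depends on the classification of finite simple groups.

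The second section constructs lisse $\ell$-adic sheaves on $S_{\Z[1/\ell]}$. They come from elliptic curves with a map of degree $2$ to $\PP^1$ and four points whose images have cross-ratio $t$. The family is singular in characteristic $2$. Its vanishing cycles do not contribute, because the automorphism group of the supersingular elliptic curve has no invariant of degree $10$.

The third section computes an Euler characteristic of these sheaves in terms of the cusp forms of weights $12$ and $16$. It shows that the criterion applies when $\ell\geq 11$.

\section{A criterion for $\Pi_\ell$ to involve all finite groups}
Let $\ell$ be any prime and $k=\overline{\F}_\ell$. In this section, a local system is a local system of finite dimensional $k$-vector spaces on a complex algebraic curve. Its monodromy group is finite, since the fundamental group is finitely generated.

\subsection{Good local systems}
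\begin{defin}
A local system on $S(\C)$ is \emph{good} if it comes from a lisse sheaf on $S_R$, that is, if its monodromy factors through a finite quotient of $\Pi_\ell$.
\end{defin}

\begin{lem}\label{basic}
The image of $\pi_1(S(\C))$ in $\Pi_\ell$ is dense, so subquotients of good local systems are good. The loops around $0$, $1$, $\infty$ have $\ell$-power order in every finite quotient of $\Pi_\ell$.
\end{lem}
\begin{proof}
A primitive $\ell$-th root of unity is a point of $S(R)$, and $\mathrm{Spec}\,R$ is simply connected. A connected finite \'etale cover of $S_R$ is therefore a normal scheme with an $R$-point, so its generic fibre is geometrically connected. This gives the density.

Such a cover descends to $\mathcal O_K[1/\ell]$ for a number field $K$. It is tamely ramified along $0$, $1$, $\infty$, because the generic points of these divisors have characteristic $0$. By Abhyankar's lemma (\cite{SGA1}, XIII, 5), its ramification indices are prime to every $p\neq\ell$.
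\end{proof}

The same remark on tameness gives the following standard result (\cite{SGA1}, XIII, 5, and \cite{SGA4h}, appendix to \emph{Th\'eor\`emes de finitude}, 1.3.3 and 2.4).

\begin{lem}\label{tame}
Let $B$ be smooth over $\mathcal O_K[1/\ell]$, let $\overline C\to B$ be a smooth curve, and let $\iota\colon C\to\overline C$ be the complement of a divisor \'etale over $B$. Let $\mathscr F$ be a lisse sheaf on $C$, $\ell$-adic or of $\ell$-power torsion. Then $\iota_!\mathscr F$ is universally locally acyclic over $B$. If $\overline C$ is proper over $B$, the higher direct images with compact support of $\mathscr F$ are lisse on $B$.
\end{lem}

\subsection{Convolution modulo $\ell$}
We use algebraically constructible perverse sheaves on $\G=\C^*$ with coefficients in $k$. A simple one is either punctual or the middle extension $\IC(W)$, placed in degree $-1$, of an irreducible local system $W$ on a dense open subset. We write $\rk(M)$ for the generic rank of $M$ and $\chi(M)$ for its Euler characteristic. If $\gamma_z$ is the local monodromy of $W$ at $z$, then
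$$\chi(\IC(W))=\sum_{z\in\G}\mathrm{rank}(\gamma_z-1).$$
So $\chi$ is additive and nonnegative on perverse sheaves, and a simple $M$ has $\chi(M)=0$ exactly when it is lisse on all of $\G$.

Let $m\colon\G\times\G\to\G$ be the product. Put $M*_!N=Rm_!(M\boxtimes N)$ and $M*_*N=Rm_*(M\boxtimes N)$. These operations are commutative and are exchanged by Verdier duality $\mathbb D$. Let $N^\vee$ be the pull-back of $\mathbb DN$ by inversion. The formula $R\mathcal Hom(\mathrm{pr}_1^*N,\mathrm{pr}_2^!C)=\mathbb DN\boxtimes C$ gives the usual adjunction
\begin{equation}\label{adj}
\Hom(M*_!N,C)=\Hom(M,N^\vee*_*C).
\end{equation}

\begin{lem}\label{conv}
Let $M$ and $N$ be simple perverse sheaves, with $M$ not lisse. Then $M*_!N$ and $M*_*N$ are perverse, of Euler characteristic $\chi(M)\chi(N)$ and of generic rank $\rk(M)\chi(N)+\chi(M)\rk(N)$. They are lisse if $N$ is lisse.
\end{lem}
\begin{proof}
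By duality it suffices to treat $M*_!N$. Convolution with a simple punctual sheaf is a translation, so we may write $M=\mathscr M[1]$ and $N=\mathscr N[1]$. Since $m$ is affine, $M*_!N$ lies in ${}^pD^{\geq0}$ (\cite{BBD}, 4.1.2). The stalk at $t$ of its $i$-th cohomology sheaf is
$$H_c^{i+2}\big(\G,\mathscr M(z)\otimes\mathscr N(t/z)\big).$$
This vanishes for $i>0$. For $i=0$ it vanishes unless the two irreducible factors are generically dual to each other. In that case they have the same nonempty set of singular points, which happens for only finitely many $t$. Hence $M*_!N$ is perverse.

The K\"unneth formula gives the Euler characteristic. For general $t$ the two factors have disjoint singular sets, and the Euler characteristic of their tensor product gives the rank. If $N$ is lisse, then $\mathscr N$ has rank one and $\mathscr N(t/z)=\mathscr N(t)\otimes\mathscr N(z)^{-1}$, so $M*_!N$ is lisse.
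\end{proof}

Let $[n]$ be the $n$-th power map of $\G$ and put $\psi=[\ell]_*$. This functor is exact and faithful on perverse sheaves. It preserves $\chi$, multiplies the rank by $\ell$, and commutes with both convolutions and with $N\mapsto N^\vee$.

\begin{lem}[Key lemma]\label{key}
Let $W$ be an irreducible good local system on $S(\C)$, of rank $r$, with $e=\mathrm{rank}(\gamma_1-1)\geq1$. For every $n$ with $\ell^n>e^2r$ there is an irreducible good local system $W_n$ on $S(\C)$ such that:
\begin{enumerate}
\item $1\leq\mathrm{rank}(\gamma_1-1)\leq e^2$ on $W_n$;
\item the rank of $W_n$ is at least $(\ell^n-e^2)r/e$;
\item if $W_n$ is the direct image by $[\ell^s]$ of a local system on $\G-\mu_{\ell^s}$, then $\ell^s\leq e^2r$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $M=\IC(W)$. For every $i\geq 0$ the sheaf $\psi^iM$ is simple. Indeed, its pull-back by $[\ell^i]$ is the sum of the translates of $M$ by $\mu_{\ell^i}$. These are simple, transitively permuted, and pairwise nonisomorphic because their singular points differ.

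By \ref{conv}, $M*_!\psi^nM$ is perverse of Euler characteristic $e^2$. Let $C$ be a simple quotient of it, so that $\chi(C)\leq e^2$. The adjunction (\ref{adj}) gives nonzero morphisms of perverse sheaves
\begin{equation}\label{twomaps}
M\longrightarrow(\psi^nM)^\vee*_*C,\qquad \psi^nM\longrightarrow M^\vee*_*C,
\end{equation}
which are injective because their sources are simple. The first one shows that $C$ is not lisse. The second one gives
$$\ell^nr\leq r\chi(C)+e\,\rk(C)\leq re^2+e\,\rk(C).$$
In particular $C$ is not punctual.

On $S(\C)$, the complex $M*_!\psi^nM$ is a local system placed in degree $-1$. It is a quotient of the local system with stalks
$$H^1_c\big(\G-\{1,t\},\,W(z)\otimes W'(t/z)\big),\qquad W'=[\ell^n]_*(W|_{\G-\mu_{\ell^n}}).$$
The local system $W'$ is good, since $[\ell^n]$ is finite \'etale over $R$. The sections $0,1,t,\infty$ of $\PP^1$ are disjoint over $S$, so the displayed local system is good by \ref{tame}. Therefore $C=\IC(W_n)$ for an irreducible good local system $W_n$ satisfying 1 and 2.

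Suppose that 3 fails for some $s$. Since $\ell^n>e^2r$, we may replace $s$ by $\min(s,n)$. Then $C=\psi^sC'$ with $C'$ simple, and
$$(\psi^nM)^\vee*_*C=\psi^sN,\qquad N=(\psi^{n-s}M)^\vee*_*C'.$$
Here $N$ is perverse with $\chi(N)\leq e^3$. The first morphism of (\ref{twomaps}) gives a nonzero morphism $[\ell^s]^*M\to N$. By Clifford's theorem, $[\ell^s]^*M$ is a sum of at most $r$ simple sheaves which are translates of one another. Their Euler characteristics are equal and have sum $\ell^se$. One of them embeds in $N$, so $\ell^se/r\leq e^3$. This is a contradiction.
\end{proof}

\subsection{Unipotent elements with a large fixed space}
Write $\mathfrak A_m$ for the alternating group. We use two results on finite groups.
\begin{itemize}
\item[(J)] (Jordan; \cite{DM}, Theorem 3.3D.) Given $d$, a primitive permutation group of large enough degree $b$ which contains a nontrivial element moving at most $d$ points contains $\mathfrak A_b$.
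\item[(L)] (Hall, Liebeck and Seitz \cite{HLS}; Guralnick and Saxl \cite{GS}, Theorem 7.1, with a better constant.) Let $N$ be large and let $\Gamma\subset\GL_N(k)$ be finite, irreducible, primitive and tensor-indecomposable. Suppose that a nonscalar element of $\Gamma$ has an eigenspace of codimension less than $\sqrt N/12$. Then $\Gamma$ contains a classical group of degree $N$ in its natural representation, or an alternating group of degree $N+1$ or $N+2$.
\end{itemize}

\begin{lem}\label{linear}
Let $d$ and $m$ be given. If $N$ is large enough, every finite irreducible primitive subgroup $\Gamma\subset\GL_N(k)$ containing a unipotent $g$ with $1\leq\mathrm{rank}(g-1)\leq d$ has $\mathfrak A_m$ as a subquotient.
\end{lem}
\begin{proof}
Write $k^N=U_1\otimes\dots\otimes U_s$, where the $U_i$ are tensor-indecomposable projective representations of $\Gamma$. They are irreducible and primitive. We have $g=g_1\otimes\dots\otimes g_s$ with all $g_i$ unipotent, and we may assume $g_1\neq1$. A complete flag of $U_2\otimes\dots\otimes U_s$ stable under $g_2\otimes\dots\otimes g_s$ gives a filtration of $k^N$ with $N/\dim U_1$ graded pieces, on each of which $g$ acts as $g_1$. Hence
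$$d\geq\frac{N}{\dim U_1}\,\mathrm{rank}(g_1-1).$$
Thus $\dim U_1\geq N/d$ and $\mathrm{rank}(g_1-1)\leq d$. For large $N$, (L) applies to the inverse image in $\mathrm{SL}(U_1)$ of the image of $\Gamma$ in $\mathrm{PGL}(U_1)$. Classical groups of large degree involve large alternating groups through their Weyl groups, and the lemma follows.
\end{proof}

\subsection{The criterion}
\begin{theo}\label{criterion}
If $\Pi_\ell$ is not a pro-$\ell$ group, then every finite group is a subquotient of a finite quotient of $\Pi_\ell$.
\end{theo}
\begin{proof}
It suffices to obtain $\mathfrak A_m$ for every $m$. A finite group which is not an $\ell$-group has a nontrivial irreducible representation over $k$. So there is a nontrivial irreducible good local system $W$. On it $\gamma_1\neq1$, since otherwise its monodromy group would be a cyclic $\ell$-group by \ref{basic}. Let $r$, $e$ and $W_n$ be as in \ref{key}, and put $d=e^2$.

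Write $W_n=[\ell^s]_*U$ with $s$ maximal, where $U$ is a local system on $\G-\mu_{\ell^s}$. Then $U$ is irreducible, and its rank $N$ tends to infinity with $n$, by 2 and 3 of \ref{key}. Its monodromy group $\Gamma$ is a subquotient of that of $W_n$. It is generated by the local monodromies $g_0$ at $0$ and $g_\zeta$ at $\zeta\in\mu_{\ell^s}$. All of them have $\ell$-power order, hence are unipotent, and
$$1\leq\sum_\zeta\mathrm{rank}(g_\zeta-1)\leq d.$$
If $\Gamma$ is primitive, we apply \ref{linear}.

Otherwise, decompose $k^N$ into $b\geq2$ blocks which $\Gamma$ permutes primitively. Suppose that every $g_\zeta$ stabilizes every block. The permutation group is then generated by $g_0$, so $b=\ell$, and $U$ is a direct image by $[\ell]$. This contradicts the maximality of $s$. So some $g_\zeta$ moves $b'\geq2$ blocks, and
$$d\geq\mathrm{rank}(g_\zeta-1)\geq\frac{b'}{2}\cdot\frac Nb.$$
This gives $b'\leq2d$ and $b\geq N/d$. For large $n$, (J) shows that $\Gamma$ has $\mathfrak A_b$ as a subquotient, with $b\geq m$.
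\end{proof}

\section{Construction of lisse sheaves on $S_{\Z[1/\ell]}$}
From now on $\ell\geq11$, and all schemes are over $\Z[1/\ell]$. Let $Y$ be the moduli scheme of elliptic curves with a basis of their $\ell$-torsion, and $E\to Y$ the universal curve. The smooth curve $Y$ has a smooth compactification $\overline Y$ whose scheme of cusps is finite \'etale (\cite{KM}, Chapter 10). The group $G=\GL_2(\F_\ell)$ acts on $E\to Y$, and the stabilizer of a geometric point $y$ is $\Aut(E_y)$. Let $V$ be the lisse sheaf with stalks $H^1(E_y,\ql)$, and put $V_n=\Sym^nV$. On any scheme over $Y$, we denote by $\HH$ the pull-back of $V_{10}$. All the constructions below are $G$-equivariant.

\subsection{A pencil attached to $\mathsf D_4$}\label{pencil}
Let $\Lambda\subset\Z^4$ be the lattice spanned by the roots $\pm e_i\pm e_j$ of $\mathsf D_4$. The roots are divided into three \emph{frames}
\begin{gather*}
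F_1=\{\pm e_1\pm e_2,\pm e_3\pm e_4\},\qquad F_2=\{\pm e_1\pm e_3,\pm e_2\pm e_4\},\\
F_3=\{\pm e_1\pm e_4,\pm e_2\pm e_3\}.
\end{gather*}
A \emph{closed subsystem} is the set of roots contained in some subgroup of $\Lambda$. Each frame has type $4\mathsf A_1$, and roots from different frames are never orthogonal. So a closed subsystem $\Phi$ is either contained in a frame or irreducible. This gives the following list, in which $\mu$ is the M\"obius function of the poset of closed subsystems.
$$
\begin{array}{c|cccccccc}
\text{type}&\emptyset&\mathsf A_1&2\mathsf A_1&\mathsf A_2&3\mathsf A_1&\mathsf A_3&4\mathsf A_1&\mathsf D_4\\ \hline
\text{number}&1&12&18&16&12&12&3&1\\
\mu(\emptyset,\Phi)&1&-1&1&2&-1&-6&1&42
\end{array}
$$
A subsystem of type $\mathsf A_2$ (resp. $\mathsf A_3$) has one (resp. two) pairs of opposite roots in each frame. For the type $4\mathsf A_1$ we have $\Lambda/\Z\Phi=\Z/2$. For the other types $\Lambda/\Z\Phi$ is free, since $\Z\Phi$ has no proper even overlattice.

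Let $A=\Hom(\Lambda,E)$, an abelian scheme over $Y$, and let $D_\alpha\subset A$ be the kernel of the root $\alpha$. We view $A$ as the space of $(P_1,P_2,P_3,P_4,Q)\in E^5$ modulo the translations $(P_i,Q)\mapsto(P_i+T,Q+2T)$, by
$$e_i-e_j\mapsto P_i-P_j,\qquad e_i+e_j\mapsto P_i+P_j-Q.$$
Let $x\colon E\to\PP^1$ be the quotient by the involution $P\mapsto Q-P$, defined locally up to $\mathrm{PGL}_2$. Let $[ij]$ be the determinant of the homogeneous coordinates of $x(P_i)$ and $x(P_j)$. Its divisor is $D_{e_i-e_j}+D_{e_i+e_j}$. The products
$$\Theta_1=[12][34],\qquad\Theta_2=[13][24],\qquad\Theta_3=[14][23]$$
are sections of one line bundle on $A$, and
\begin{equation}\label{three}
\mathrm{div}\,\Theta_i=\sum_{\alpha\in F_i/\pm}D_\alpha,\qquad\Theta_2=\Theta_1+\Theta_3.
\end{equation}
This is the three-term identity of Weierstrass. The function $c=\Theta_1/\Theta_2$ is the cross-ratio of the four points $x(P_i)$.

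Let $A'$ be the blow-up of the zero section of $A$. Its exceptional divisor is $P=Y\times\PP^3$, where $\PP^3$ is the space of lines in $\Hom(\Lambda,\G_a)$, and $G$ acts on $P$ through the first factor. Let $\varepsilon$ be a local equation of $P$. The sections $\Theta_i'=\Theta_i/\varepsilon^4$ satisfy (\ref{three}) with the strict transforms $D'_\alpha$. On $\PP^3$ they span the classical pencil of desmic quartics.

The roots $\alpha$ such that $D'_\alpha$ passes through a given geometric point of $A'$ form a closed subsystem other than $\mathsf D_4$. We call its type the \emph{type} of the point. The points of type $\emptyset$ form an open set $A^\circ\sqcup P^\circ$, with $A^\circ\subset A$ and $P^\circ\subset P$.

Let $z$ be the parameter at the origin of $E$ given by a local Weierstrass equation. Near a point with subsystem $\Phi$ of type $\mathsf A_2$ or $\mathsf A_3$, the divisor $D'_\alpha$, for $\alpha\in\Phi$, has the equation $y_\alpha=z\circ\alpha$, or $y_\alpha=(z\circ\alpha)/\varepsilon$ if the point is on $P$. A base of $\Phi$ extends to a basis of $\Lambda$, so the corresponding $y_\alpha$ are part of a system of coordinates relative to $Y$. By the formal group law, $y_\alpha$ is linear in $\alpha$ modulo the square of the ideal they generate. In particular, the points of type $\mathsf A_3$ form a closed subscheme $B_3\subset A'$, smooth of relative dimension $1$ over $Y$.

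\begin{defin}
Let $A''$ be the blow-up of $A'$ along $B_3$. We define $X\subset A''\times S$ as the pull-back of the divisor $\Theta'_1=t\,\Theta'_2$, minus twice the new exceptional divisor. We denote by $f\colon X\to Y\times S$ and $\pi\colon X\to S$ the projections, and we put
$$\VV^i=(R^i\pi_!\HH)^G.$$
\end{defin}

\begin{theo}\label{lisse}
The sheaves $\VV^i$ are lisse on $S_{\Z[1/\ell]}$.
\end{theo}

\subsection{The singular points}
Since $t$ and $1-t$ are invertible on $S$, at a point of $X$ either all the $\Theta_i'$ vanish or none does. So $X$ lies over the points of type $\emptyset$, $\mathsf A_2$ or $\mathsf A_3$. Over $A^\circ\sqcup P^\circ$ it is the graph of $c$.

We need the expansion of $c$ along $P^\circ$. Normalize $P_4=0$, and define coordinates $(\varepsilon,a,b,v)$ by
$$z(P_i)=\varepsilon u_i,\qquad (u_1,u_2,u_3,u_4)=(a,b,1,0),\qquad z(Q)=\varepsilon v.$$
On $P^\circ$ the functions $u_i-u_j$ and $u_i+u_j-v$ are invertible for $i\neq j$. The formal group law is $z+z'-a_1zz'+\cdots$, where $a_1$ is the first Weierstrass coefficient.

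\begin{lem}\label{expansion}
Along $P^\circ$, the function $c$ is congruent modulo $\varepsilon^2$ to the cross-ratio of the four functions
$$\eta_i=u_i(v-u_i)(1+a_1\varepsilon u_i).$$
\end{lem}
\begin{proof}
We work in the completion along the zero section. For a variable point $T$ of $E$, the function $\xi(T)=z(T)z(Q-T)$ is the norm of $z$ under $x$. It is a formal coordinate on $\PP^1$ at $x(0)$. A suitable affine coordinate of $x$ is therefore a power series in $\xi$ with invertible linear coefficient. We have $z(Q-T)=(z(Q)-z(T))(1+a_1z(T))$ up to terms of degree $3$, so $\xi(P_i)\equiv\varepsilon^2\eta_i$ modulo $\varepsilon^4$. The differences $\eta_i-\eta_j$ are invertible along $P^\circ$, and the lemma follows.
\end{proof}

\begin{prop}\label{singular}
The morphism $f$ is proper, and it is smooth except possibly at the following geometric points.
\begin{enumerate}
\item In characteristic different from $2$, the points of $A^\circ$ where $2P_i=Q$ for all $i$. At these points $\pi$ is smooth.
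\item In characteristic $2$, the points of $P^\circ$ where $v=0$, $a+b=1$ and $a_1=0$. There are finitely many of them in each fibre of $\pi$.
\end{enumerate}
In both cases $j(E)=256(t^2-t+1)^3/t^2(t-1)^2$.
\end{prop}
\begin{proof}
Properness is clear. We go through the types.

\emph{Type $\mathsf A_2$.} Up to units, $\Theta_1'$ and $\Theta_2'$ are two relative coordinates, so $f$ is smooth.

\emph{Type $\mathsf A_3$.} A fibre of the exceptional divisor over $B_3$ is a projective plane. In it, the initial forms of the $\Theta'_i$ define the three pairs of opposite sides of a complete quadrangle, namely the arrangement $\mathsf A_3$. These are the only singular conics through the four vertices, and by (\ref{three}) they correspond to $t=0,\infty,1$. So $X$ meets the plane in a smooth conic, and $f$ is smooth along it.

\emph{Points of $A^\circ$.} Here $f$ is smooth wherever the differential of $c$ relative to $Y$ is nonzero. This holds if $x$ is unramified at some $P_i$, as one sees by moving $P_i$ alone. Otherwise the $P_i$ are four distinct solutions of $2P=Q$. The characteristic is then not $2$, and $c$ is a Legendre parameter of $E$. The locus of these points is \'etale over $Y$, and the Legendre parameter maps it to $S$ by an \'etale morphism. So $\pi$ is smooth there.

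\emph{Points of $P^\circ$.} By \ref{expansion}, the restriction of $c$ to $P^\circ$ is the cross-ratio $c_0(a,b,v)$ of the $u_i(v-u_i)$. As a function of $(u_1,\dots,u_4,v)$, this cross-ratio is invariant under the translations and homotheties used to normalize. So, moving one $u_i$ as before, we see that $dc_0\neq0$ unless $2u_i=v$ for all $i$. Since the $u_i$ are distinct, this forces the characteristic to be $2$ and $v=0$.

At such a point, the differentials relative to $Y$ satisfy $d\eta_i=u_i\,dv+a_1u_i^3\,d\varepsilon$. Hence
$$\frac{dc}{c}=\sum_{ij\in\{12,34,13,24\}}\frac{dv+a_1(u_i^2+u_iu_j+u_j^2)\,d\varepsilon}{u_i+u_j},$$
which is
\begin{equation}\label{dc}
\frac{dc}c=\frac{a(b+1)}{(a+1)(a+b)}\left(\frac{a+b+1}{b}\,dv+a\,a_1\,d\varepsilon\right).
\end{equation}
The elements $a,b,1,0$ are distinct. So $dc$ vanishes exactly when $a+b=1$ and $a_1=0$. The curve $E$ is then supersingular, with $j(E)=0$, and $t=c=b^{-4}$. This gives the finiteness.
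\end{proof}

\subsection{Vanishing cycles in characteristic $2$}
Let $T\to S$ be a morphism from a strictly henselian trait of residue characteristic $2$. Let $p$ be a geometric point of the special fibre of $X_T$ which is as in 2 of \ref{singular}, and $y$ its image in $Y$. The group $\Aut(E_y)$ is isomorphic to $\mathrm{SL}_2(\F_3)$. It fixes $p$, since $p$ lies on $P$.

\begin{lem}\label{trivial}
The group $\Aut(E_y)$ acts trivially on the stalks at $p$ of the sheaves of vanishing cycles of $\ql$ for $X_T\to T$.
\end{lem}
\begin{proof}
This group is generated by its elements of order $3$. Let $g$ be one of them. We adjoin the cube roots of unity to the base and work near $p$, where $X$ is identified with $A'$ and $\pi$ with $c$.

Since $3$ is invertible, averaging under $g$ gives a local equation $\varepsilon'$ of $P$ with $g^*\varepsilon'=\lambda\varepsilon'$, for a cube root of unity $\lambda$. It also gives $g$-invariant functions $a',b',v'$ which agree with $a,b,v$ on $P$. Define a regular function $h$ by
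$$c=c_0(a',b',v')+\varepsilon'h.$$
Since $c$ is invariant, $g^*h=\lambda^{-1}h$.

Consider, in the geometric fibre of characteristic $2$, the curve $Y\times\{u\}\subset P$ passing through $p$. The differential of $c_0$ vanishes at $u$. So (\ref{dc}) shows that the restriction of $h$ to this curve is a unit times $a_1$. Now $a_1$ is the Hasse invariant, which has a simple zero at $y$ by Igusa's theorem (\cite{KM}, 12.4.3). It follows that $(a',b',v',\varepsilon',h)$ is \'etale at $p$ and maps $p$ to a point with $\varepsilon'=h=0$.

We may therefore compute the vanishing cycles, with their action of $g$, on the family $c_0(a',b',v')+\varepsilon'h=t$ in an open subset of $\mathbb A^5_T$. The group $\G_m$ acts on this family, with weight $1$ on $\varepsilon'$ and $-1$ on $h$. It fixes the image of $p$, and $g$ acts as an element of $\G_m$. Vanishing cycles commute with smooth pull-back, so they are $\G_m$-equivariant. A connected group acts trivially on the stalk of an equivariant sheaf at a fixed point.
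\end{proof}

\begin{lem}\label{ten}
We have $(\Sym^{10}H^1(E_y,\ql))^{\Aut(E_y)}=0$.
\end{lem}
\begin{proof}
The elements $\pm1$ have trace $11$. The other $22$ elements have eigenvalues $\zeta^{\pm1}$ on $H^1$, with $\zeta$ of order $3$, $4$ or $6$. Since $\zeta^{12}=1$, their trace is $(\zeta^{11}-\zeta^{-11})/(\zeta-\zeta^{-1})=-1$. The sum of the traces is $0$.
\end{proof}

\subsection{Proof of theorem \ref{lisse}}
The sheaves $\VV^i$ are constructible. So it suffices to show that their specialization maps are bijective along every strictly henselian trait $T\to S$.

Let $\iota\colon Y\times S\to\overline Y\times S$ be the inclusion and put $K=\iota_!Rf_*\HH$. Then $R\pi_!\HH$ is the direct image of $K$ by a proper morphism. The cone of its specialization map is the cohomology of the vanishing cycles of $K$, and we must show that this has no $G$-invariants.

The equation for $j(E)$ in \ref{singular} defines a subscheme of $Y\times S$ which is finite over $S$. It is therefore closed in $\overline Y\times S$ and disjoint from the cusps. Outside it, $f$ is smooth and proper, so $Rf_*\HH$ has lisse cohomology sheaves. By \ref{tame}, $K$ has no vanishing cycles at the cusps.

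Over $Y$, the vanishing cycles of $K$ are the direct image under $f$ of those of $\HH$. By \ref{singular}, they are zero unless the residue characteristic is $2$, and in that case they are supported at finitely many points $p$. The stabilizer of $p$ in $G$ is $\Aut(E_y)$. The orbit of $p$ thus contributes the spaces
$$\big((R^i\Phi\,\ql)_p\otimes\Sym^{10}H^1(E_y,\ql)\big)^{\Aut(E_y)}$$
to the $G$-invariants. They vanish by \ref{trivial} and \ref{ten}.\hfill$\Box$

\section{The criterion is satisfied for $\ell\geq11$}
\subsection{An Euler characteristic}
We compute in the Grothendieck ring of $\ql$-representations of $\Gal(\qb/\Q)$. Let $L$ be the class of $\ql(-1)$. The Euler characteristic with compact support of $S_\qb$ is $L-2$. Let $\rho_{12}$ and $\rho_{16}$ be the two-dimensional representations attached by Deligne \cite{De} to the cusp forms of level one
$$q-24q^2+\cdots\quad\text{and}\quad q+216q^2+\cdots$$
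of weights $12$ and $16$. For a scheme $Z$ with a $G$-equivariant morphism to $Y$, put
$$e(Z)=\sum_n(-1)^n\big[H^n_c(Z_\qb,\HH)^G\big].$$
The Leray spectral sequence gives
\begin{equation}\label{leray}
e(X)=\sum_{i,j}(-1)^{i+j}\big[H^j_c(S_\qb,\VV^i)\big].
\end{equation}

\begin{prop}\label{euler}
We have $e(X)\equiv-(\rho_{16}+11\rho_{12}+48)$ modulo $L-2$.
\end{prop}
\begin{proof}
For even $n>0$, the Eichler--Shimura theory (\cite{De}) gives the $G$-invariant part of the Euler characteristic with compact support of $V_n$ on $Y_\qb$. It is $-1-\rho_{n+2}$ for $n=10,14$, and it is $-1$ for $n=6,8,12$, as there are no cusp forms of weight $8$, $10$ or $14$. In particular $e(Y)=-1-\rho_{12}$. The group $\Gamma_0(2)$ has two cusps, both rational, and its cusp forms of weight $12$ are spanned by the two oldforms. So the nonzero $2$-torsion points contribute $-2-2\rho_{12}$, and
$$e(E[2])=3\,e(Y).$$

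The part of $X$ over the points of type $\mathsf A_2$ is a product with $S$. The part over $B_3$ is a smooth conic bundle over $B_3\times S$. Both contribute multiples of $L-2$, so
$$e(X)\equiv e(A^\circ)+e(P^\circ).$$
By M\"obius inversion, $e(A^\circ)=\sum_\Phi\mu(\emptyset,\Phi)\,e(\Hom(\Lambda/\Z\Phi,E))$. Let $w=1-V+L$ be the class of the cohomology of the fibres of $E$. The table of \ref{pencil} shows that $e(A^\circ)$ is the invariant Euler characteristic of the product of $V_{10}$ with
$$w^4-12w^3+50w^2-84w+3\cdot3+42=(w-1)(w-3)^2(w-5)+6.$$
The same table, with $\G_{a,\Q}$ in place of $E$, gives $e(P^\circ)=(L-3)^2(L-5)\,e(Y)$.

We now put $L=2$, so that $w=3-V$. The sum of the two factors becomes
$$V^2(V^2-4)+6-3=V^4-4V^2+3.$$
The rule $V\cdot V_n=V_{n+1}+LV_{n-1}$ gives
$$(V^4-4V^2+3)\,V_{10}\equiv V_{14}+4V_{12}+11V_{10}+16V_8+16V_6.$$
The coefficients have sum $48$, and the proposition follows.
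\end{proof}

\begin{rem}
This gives a numerical check of theorem \ref{lisse} at the prime $2$. Since $S(\F_2)$ is empty, that theorem and \ref{tame} imply that the geometric Frobenius at $2$ has trace $0$ on $e(X)$. Indeed, $216+11\cdot(-24)+48=0$.
\end{rem}

\subsection{Application to the question}
\begin{prop}\label{notprol}
For $\ell\geq11$, the group $\Pi_\ell$ is not a pro-$\ell$ group.
\end{prop}
\begin{proof}
Suppose that it is. By \ref{lisse}, each $\VV^i$ has a lattice which is lisse on $S_{\Z[1/\ell]}$. The group $\pi_1(S_\qb)$ acts on its reduction modulo $\ell$ through $\Pi_\ell$, hence through an $\ell$-group. Being normal in $\pi_1(S_\Q)$, it acts trivially on each simple constituent of this reduction over $S_\Q$. These constituents therefore come from representations of $\Gal(\qb/\Q)$. Let $\mathcal K$ be the Grothendieck ring of $\F_\ell$-representations of $\Gal(\qb/\Q)$. By (\ref{leray}), the reduction of $e(X)$ is divisible by $L-2$ in $\mathcal K$. By \ref{euler}, so is
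$$\kappa=\overline\rho_{16}+11\,\overline\rho_{12}+48.$$

The character $L$ has order $d=\ell-1$ modulo $\ell$. Define an additive map $\nu\colon\mathcal K\to\Z/(2^d-1)$ by sending $L^i$ to $2^i$ and all other simple representations to $0$. It vanishes on $(L-2)\mathcal K$, so $\nu(\kappa)=0$.

A nonempty sum of fewer than $d$ powers of $2$ is never zero modulo $2^d-1$. To see this, take the exponents modulo $d$ and merge equal terms until the exponents are distinct. The result lies strictly between $0$ and $2^d-1$.

Now $48=2^4+2^5$ and $11=1+2+2^3$, and each of $\nu(\overline\rho_{12})$, $\nu(\overline\rho_{16})$ is a sum of at most two powers of $2$. So $\nu(\kappa)$ is a nonempty sum of at most $2+6+2=10$ powers of $2$. This is a contradiction for $\ell\geq13$. For $\ell=11$, the Frobenius at $2$ has characteristic polynomial
$$T^2+24T+2^{11}\equiv T^2+2T+2$$
on $\overline\rho_{12}$, which is irreducible over $\F_{11}$. Then $\nu(\overline\rho_{12})=0$, and $\nu(\kappa)$ is a nonempty sum of at most $4$ powers of $2$. As $d=10$, this is again a contradiction.
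\end{proof}

\begin{proof}[Proof of the main theorem]
By \ref{notprol}, theorem \ref{criterion} applies to every $\ell\geq11$. By \ref{basic}, each finite quotient of $\Pi_\ell$ is the Galois group of a three-point cover with good reduction outside $\ell$.
\end{proof}

\begin{rem}
For $\ell=2,3,5,7$, theorem \ref{criterion} reduces the same statement to the existence of one Galois three-point cover with good reduction outside $\ell$ whose degree is not a power of $\ell$. We do not know whether there is one.
\end{rem}

\end{document}
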